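\documentclass[twoside,12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\arraystretch}{1.2}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Jordan blocks of central elements]{Jordan blocks of central elements,\\
and Oliver's $p$-group conjecture for $p\geq5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $p$-group acting faithfully on a finite-dimensional vector
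space $V$ over $\F_p$. Suppose that a nontrivial elementary abelian subgroup
$E$ of $G$ satisfies $|E|\geq|V:C_V(E)|$. We prove, for odd $p$, that $G$ has a
nontrivial normal subgroup $Q$ with $[V,Q,Q,Q]=0$. Thus some nontrivial central
element of $G$ has no Jordan block of size greater than~$3$. This establishes,
for every prime $p\geq5$, Oliver's conjecture that the Thompson subgroup $J(S)$
of a finite $p$-group $S$ lies in the Oliver subgroup $\X(S)$. Earlier results
of Green, H\'ethelyi, Lilienthal, Mazza and Lynd restrict the structure of
$S/\X(S)$. The case $p=3$ is not settled here.
\end{abstract}

\maketitle
\centerline{AMS Subject Classification (2020): 20D15, 20C20, 15A21}

\section{Introduction}\label{S:Intro}

Let $p$ be an odd prime, and let $G$ be a group of $n\times n$ upper
unitriangular matrices over $F:=\F_p$, acting on the space $V$ of column
vectors. Every faithful finite-dimensional representation of a finite $p$-group
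over $F$ has this form in a suitable basis. An element of order $p$ has Jordan
blocks of size at most~$p$. We are concerned with a hypothesis which forces a
\emph{central} element to have only small blocks, namely that $G$ has an
elementary abelian subgroup whose rank is at least the codimension of its fixed
space.

The question comes from topology. While proving the Martino--Priddy conjecture
on $p$-completed classifying spaces at odd primes, Oliver~\cite{O} defined a
characteristic subgroup $\X(S)$ of a finite $p$-group $S$, and conjectured that
it contains the Thompson subgroup $J(S)$, see~\cite[Conjecture~3.9]{O}. This
containment implies the existence and uniqueness of centric linking systems for
the saturated fusion systems over~$S$. That consequence was later obtained in
other ways by Chermak~\cite{C}, and by Glauberman and Lynd~\cite{GlL}, but
their work does not decide the conjecture itself.

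\begin{definition}\label{D:}
Let $G$ and $V$ be as above, and let $S$ be a finite $p$-group. Write
$[P,Q;k]$ for the commutator $[P,Q,\dots,Q]$ with $k$ copies of $Q$.
\begin{itemize}
\item[\textup{(a)}] A subgroup $H$ of $G$ is \textbf{quadratic} if $[V,H;2]=0$,
  and \textbf{cubic} if $[V,H;3]=0$. An element $g$ is quadratic if
  $(g-1)^2=0$.
\item[\textup{(b)}] An \textbf{offender} is a nontrivial elementary abelian
  subgroup $E$ of $G$ with $|E|\geq|V:C_V(E)|$.
\item[\textup{(c)}] The \textbf{Thompson subgroup} $J(S)$ is generated by the
  elementary abelian subgroups of $S$ of greatest order.
\item[\textup{(d)}] A \textbf{$k$-series} is a chain
  $1=Q_0\leq Q_1\leq\cdots\leq Q_\ell$ of normal subgroups of $S$ such that
  $[\Omega_1(C_S(Q_{i-1})),Q_i;k]=1$ for $1\leq i\leq\ell$.
\item[\textup{(e)}] The largest subgroup of $S$ occurring in a $k$-series is
  denoted $\X(S;k)$. The \textbf{Oliver subgroup} is $\X(S):=\X(S;p-1)$.
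\end{itemize}
\end{definition}

Green, H\'ethelyi and Lilienthal~\cite{GHL} showed that Oliver's conjecture is
equivalent to the following statement about Jordan blocks: if $G$ has an
offender, then some central element of order $p$ has no block of size~$p$. Our
main result gives a bound which is independent of~$p$.

\begin{theorem}\label{T:cubic}
If $G$ has an offender, then $G$ has a nontrivial cubic normal subgroup. In
particular, some central element $z$ of order $p$ satisfies $(z-1)^3=0$.
\end{theorem}

\begin{theorem}\label{T:Oliver}
If $p\geq5$ and $S$ is a finite $p$-group, then
\[
  J(S)\leq\X(S;3)\leq\X(S).
\]
Thus Oliver's conjecture is true for all primes $p\geq5$.
\end{theorem}

The closest earlier results known to us are listed in Table~\ref{Tab:known}.
Each restricts the group $S/\X(S)$, whereas Theorem~\ref{T:Oliver} has no such
hypothesis. Further families of groups are treated in~\cite{GHM2}, where it is
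also conjectured that `cubic' can be replaced by `quadratic' in
Theorem~\ref{T:cubic}. Most of the earlier proofs verify a stronger assertion
about weakly closed quadratic subgroups, which Green and Lynd~\cite{GrL} showed
to be false in general. Note that Theorem~\ref{T:cubic} says nothing when
$p=3$. We prove neither Oliver's conjecture for $p=3$, nor the quadratic
conjecture of~\cite{GHM2}.

\begin{table}[!ht]
\caption{Hypotheses previously known to imply $J(S)\leq\X(S)$.}\label{Tab:known}
\begin{tabular}{|l|c|c|} \hline
Hypothesis on $S/\X(S)$ & Primes & Source\\ \hline
class at most $2$ & $p\geq3$ & \cite{GHL}\\
class at most $4$, or metabelian & $p\geq3$ & \cite{GHM1}\\
maximal class, or rank at most $p$ & $p\geq3$ & \cite{GHM1}\\
class at most $\log_2(p-2)+1$ & $p\geq5$ & \cite{L}\\ \hline
\end{tabular}
\end{table}

Why is it hard to reach the centre? An offender always contains nontrivial
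quadratic elements, but multiplying their conjugates together can lengthen the
Jordan blocks, just as it does in a tensor product. For example, let
$C_p\wr C_p$ act on $F[x_1,\dots,x_p]/(x_1^2,\dots,x_p^2)$, with the base group
generated by the multiplications by $1+x_i$, and the top group permuting the
variables. Each $1+x_i$ is quadratic. However, the centre is generated by
$z=\prod_i(1+x_i)$, and the lowest homogeneous part of $(z-1)^{p-1}$ is
$(x_1+\cdots+x_p)^{p-1}\neq0$. Hence the \emph{size} of the offender must be
used.

Our approach resembles the method by which Glasby, Praeger and
Xia~\cite[Section~2]{GPX} study a tensor product of Jordan blocks. They regard
commuting unipotent matrices as multiplications in a commutative algebra,
exchange the unipotent element $(1+x)(1+y)$ for the nilpotent element $x+y$, and
compute with annihilators. We likewise exchange quadratic subgroups for linear
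spaces of nilpotent matrices, and an abelian normal subgroup for the commutative
algebra $R$ which it spans. An arbitrary module is not an algebra, so we
introduce a generic vector $\psi$. The cyclic module $\psi R$, which is a
quotient of $R$ after extending scalars, is analogous to the polynomial
algebra of~\cite{GPX}. The main new step, Proposition~\ref{P:descent}, is an
induction along a central series which controls the matrices that
annihilate~$\psi$.

Section~\ref{S:Basic} sets up this linear algebra. In Section~\ref{S:quad} we
prove the following result, which allows us to assume that the conjugates of an
offender normalize one another.

\begin{theorem}\label{T:quad}
If $G$ has an offender, then it has a quadratic offender which is normalized by
every quadratic element of $G$.
\end{theorem}

\noindent
For $p\geq5$, Lynd~\cite{L} proved that some quadratic offender is normal in its
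normal closure, and this would suffice for our purposes. The idea of taking a
limit of conjugate subgroups is due to Alperin and Glauberman~\cite{AG}. We
give a short matrix proof along these lines, which also covers $p=3$.

Theorem~\ref{T:cubic} is proved in Section~\ref{S:descent}. In
Section~\ref{S:Oliver} we deduce Theorem~\ref{T:Oliver}, and locate the step
which excludes $p=3$.

\section{Notation and basic results}\label{S:Basic}

Let $M$ be the algebra of $n\times n$ matrices over $F$, and let $U$ be the
space of row vectors. For $a,b\in M$ and $g\in G$ write $a^g:=g^{-1}ag$ and
$[a,b]:=ab-ba$. Group commutator brackets are used only for subgroups and
modules. A product of subspaces means the span of the products of their
elements.

Part~(c) of the first lemma is a case of the replacement theorem of Thompson and
Timmesfeld~\cite{T}. We include the usual proof.

\begin{lemma}\label{L:lin}
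\
\begin{itemize}
\item[(a)] The quadratic subgroups of $G$ are the sets $1+\fe\subseteq G$ where
  $\fe$ is a subspace of $M$ with $\fe^2=0$. Such a subgroup is an offender if
  and only if $\fe\neq0$ and $\dim\fe\geq\dim U\fe$.
\item[(b)] If $g=1+x$ is quadratic and $a\in M$, then $[a,x]$ and $xax$ lie in
  the span of $a^g-a$ and $a^{g^{-1}}-a$. In particular, if $g$ normalizes a
  subspace $\fa$ of $M$, then $[a,x]$ and $xax$ lie in $\fa$ for all $a\in\fa$.
\item[(c)] If $G$ has an offender, then it has a quadratic offender.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $E$ is quadratic and $1+e,1+f\in E$, then $ef=0$ and
$(1+e)(1+f)=1+e+f$. Hence $\fe:=E-1$ is an additive group isomorphic to $E$,
and so is an $F$-subspace. The converse is clear. Since $C_V(E)$ is the
annihilator in $V$ of $U\fe$, we have $|V:C_V(E)|=|U\fe|$.

(b) For a scalar or an indeterminate $\tau$ we have
\begin{equation}\label{E:conj}
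  (1-\tau x)\,a\,(1+\tau x)=a+\tau[a,x]-\tau^2xax.
\end{equation}
Put $\tau=\pm1$, and recall that $p$ is odd.

(c) Among the offenders with $|E|\,|C_V(E)|$ maximal, choose $E$ of least
order, and set $C:=C_V(E)$. Fix $v\in V$. Let $W$ be the span of the vectors
$(h-1)v$ with $h\in E$, and set $B:=C_E(W)$. If $g,h\in E$ and $gv-hv\in C$,
then $(h^{-1}g-1)v\in C$, and so $h^{-1}g\in B$ as $E$ is abelian. Thus the
vectors $(h-1)v$ represent at least $|E:B|$ cosets of $C$, and
\[
  |B|\,|C_V(B)|\geq|B|\,|W+C|\geq|E|\,|C|\geq|V|.
\]
The $p$-group $E$ acts on the nonzero space $V/C$, so
$W+C\subseteq[V,E]+C\neq V$. Therefore $B\neq1$, and the choice of $E$ gives
$B=E$. As $v$ was arbitrary, $E$ is quadratic.
\end{proof}

Next we define limits of subspaces. Let $K=F(\xi_1,\dots,\xi_d)$ be a rational
function field. For a subspace $W$ of $U$ or $M$, write $KW$ for its $K$-span.
This operation preserves dimensions, sums, intersections and kernels of linear
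maps. Order the monomials lexicographically with $\xi_d>\cdots>\xi_1$. Let
$\cO$ consist of $0$ and the fractions $f/h$ for which the leading monomial of
$f$ does not exceed that of~$h$. Then $\cO$ is a valuation ring of $K$ with
residue field $F$. The residue of $f/h$ is the quotient of the leading
coefficients if the leading monomials agree, and is $0$ otherwise.

The \emph{limit} $\ol Y$ of a $K$-subspace $Y$ of $KU$ or $KM$ is the set of
residues of those elements of $Y$ whose entries all lie in $\cO$. It is an
$F$-subspace of $U$ or $M$. Taking limits preserves inclusions, and
$\ol{KW}=W$.

\begin{lemma}\label{L:lim}
If $Y$ is a $K$-subspace of $KU$ or $KM$, and $Z$ is a $K$-subspace of $KM$,
then $\dim_F\ol Y=\dim_KY$ and $\ol Y\,\ol Z\subseteq\ol{YZ}$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the free $\cO$-module of vectors, or matrices, with entries
in~$\cO$. Then $\Lambda/(Y\cap\Lambda)$ is a finitely generated torsion-free
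module over a valuation ring, and hence is free. Thus $Y\cap\Lambda$ is a direct
summand of $\Lambda$ of rank $\dim_KY$, which proves the first claim. The second
holds because taking residues is a ring homomorphism.
\end{proof}

For the rest of this section take $d=n$, and call
$\psi:=(\xi_1,\dots,\xi_n)\in KU$ the \emph{generic vector}. For $g\in G$ let
$\sigma_g$ be the automorphism $f(\psi)\mapsto f(\psi g)$ of $K$, applied
entrywise to vectors and matrices. For $u\in KU$ and $y\in KM$ set
\[
  g*u:=\sigma_g(u)g^{-1}\qquad\textup{and}\qquad g*y:=g\,\sigma_g(y)g^{-1}.
\]
These are semilinear actions of $G$ which respect the products $uy$ and $yy'$.
Moreover,
\begin{equation}\label{E:star}
  g*\psi=\psi\qquad\textup{and}\qquad g*(K\fa)=K(g\fa g^{-1})
  \quad\textup{for each subspace $\fa$ of $M$.}
\end{equation}

Part~(a) of the next lemma is an explicit case of the `going down' argument for
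fixed points of Koll\'ar and Szab\'o~\cite{KS}. Part~(b) is a familiar fact about
spaces of matrices of bounded rank, \emph{cf.}~\cite{Fl}.

\begin{lemma}\label{L:gen}
\
\begin{itemize}
\item[(a)] If $Y$ is a $K$-subspace of $KM$ and $g\in G$, then
  $\ol{g*Y}=g\ol Yg^{-1}$.
\item[(b)] Suppose that $\fa$ is a subspace of $M$, and $x\in K\fa$ satisfies
  $\psi x=0$. Then for each $u\in KU$ there exists $x'\in K\fa$ such that
  $ux=\psi x'$.
\item[(c)] Suppose that $R$ is a commutative subalgebra of $M$, and $Y$ is a
  $K$-subspace of $KR$. If $\psi Y^2=0$, then $Y^3=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) As $g$ is upper unitriangular, $\sigma_g(\xi_j)-\xi_j$ is a linear
combination of $\xi_1,\dots,\xi_{j-1}$. Hence $\sigma_g$ does not change the
leading term of any polynomial. It therefore preserves $\cO$ and acts trivially
on the residue field, and (a) follows.

(b) Given $u=(u_1,\dots,u_n)\in KU$, apply the derivation
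$\partial:=\sum_ju_j\,\partial/\partial\xi_j$ of $K$ entrywise. Then
$\partial\psi=u$. Also $\partial$ maps $K\fa$ into itself, because $K\fa$ has a
basis of constant matrices. Differentiating $\psi x=0$ gives
$ux+\psi\,\partial x=0$, so we may take $x'=-\partial x$.

(c) Let $a,b,c\in Y$, and let $u$ and $\partial$ be as in (b). Differentiating
$\psi ab=0$ and then multiplying by $c$ gives
\[
  uabc=-\psi(\partial a)bc-\psi a(\partial b)c
      =-\psi bc(\partial a)-\psi ac(\partial b)=0,
\]
since $\partial a$ and $\partial b$ lie in the commutative algebra $KR$. As $u$
was arbitrary, $abc=0$.
\end{proof}

\section{The quadratic offender}\label{S:quad}

In this section limits are taken over $K=F(\tau)$, so they are limits as
$\tau\to\infty$.

\begin{proof}[Proof of Theorem~\textup{\ref{T:quad}}]
Since $G$ is a $p$-group, there is a chain of subspaces
$0=M_0<M_1<\cdots<M_{n^2}=M$ such that $a^g-a\in M_{\ell-1}$ whenever
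$\ell\geq1$, $a\in M_\ell$ and $g\in G$. By Lemma~\ref{L:lin}(c) we may choose a
quadratic offender $E=1+\fe$ for which
\[
  \mu(\fe):=\sum_{\ell}\dim(\fe\cap M_\ell)
\]
is maximal. Suppose that some quadratic element does not normalize $E$. We will
construct a quadratic offender $1+\ff$ with $\mu(\ff)>\mu(\fe)$.

Let $H$ be generated by the quadratic elements of $N_G(E)$, so that
$E\trianglelefteq H$. Take a series
$H=H_0\trianglelefteq H_1\trianglelefteq\cdots\trianglelefteq G$, and let $j$ be
least such that $H_j$ contains a quadratic element $g=1+x$ outside $H$. Then $H$
is generated by all the quadratic elements of $H_{j-1}$, and so
$H\trianglelefteq H_j$. Thus $g$ normalizes $H$ but not $E$. Set
\[
  \fe_s:=g^{-s}\fe g^s\quad\textup{for $s\in F$,}\qquad\textup{and}\qquad
  \fh:=\sum_{s\in F}\fe_s.
\]
The subgroups $1+\fe_s$ are all normal in $H$. By Lemma~\ref{L:lin}(b) we have
$[e,f]\in\fe_s$ for $e\in\fe_s$ and $f\in\fh$.

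We claim that $\fh^3=0$. For $e,e''\in\fe$ and $f\in\fh$ we have
$efe''=e[f,e'']+ee''f=0$. Taking $f=(1-x)e'(1+x)$ with $e'\in\fe$ shows that
$exe'xe''=0$. Since $eg^se'=s\,exe'$, it follows that
\[
  \fe_s\fe_{s'}\fe_{s''}=g^{-s}\fe g^{s-s'}\fe g^{s'-s''}\fe g^{s''}
  \subseteq g^{-s}\,\fe x\fe x\fe\,g^{s''}=0,
\]
as claimed. For $a\in\fh$ define $\exp(a):=1+a+\frac12a^2$. Expanding, and using
$\fh^3=0$, gives $\exp(a)^s=\exp(sa)$ and
\begin{align*}
  \exp([a,b])&=\exp(-a)\exp(-b)\exp(a)\exp(b),\\
  \exp(a+b)&=\exp(a)\exp(b)\exp(-\tfrac12[a,b])
\end{align*}
for $a,b\in\fh$. Hence $\{a\in\fh\mid\exp(a)\in G\}$ is a subspace. It contains
each $\fe_s$, and so
\begin{equation}\label{E:exp}
  \exp(\fh)\subseteq G.
\end{equation}

For a subspace $\fa$ of $M$ write $\fa(\tau):=(1-\tau x)(K\fa)(1+\tau x)$; this
is a conjugate of $K\fa$. Set $\ff:=\ol{\fe(\tau)}$. By~\eqref{E:conj} and
Lemma~\ref{L:lin}(b) we have $\fe(\tau)\subseteq K\fh$, and hence
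$\ff\subseteq\fh$. Lemma~\ref{L:lim} gives $\ff^2=0$ and
\[
  \dim U\ff\leq\dim_K\bigl((KU)\fe(\tau)\bigr)=\dim U\fe\leq\dim\fe=\dim\ff.
\]
Thus $1+\ff=\exp(\ff)$ lies in $G$ by~\eqref{E:exp}, and it is a quadratic
offender by Lemma~\ref{L:lin}(a).

It remains to compare $\mu(\ff)$ and $\mu(\fe)$. For each $\ell$, the limit of
$(\fe\cap M_\ell)(\tau)$ lies in $\ff\cap M_\ell$. Therefore
$\dim(\ff\cap M_\ell)\geq\dim(\fe\cap M_\ell)$. Now let $\ell$ be least such that
$g$ does not normalize $\fe\cap M_\ell$. Then $g$ normalizes
$\fa:=\fe\cap M_{\ell-1}$, so $K\fa=\fa(\tau)\subseteq\fe(\tau)$ and
$\fa\subseteq\ff$. Choose $e\in\fe\cap M_\ell$ with $e^g\notin\fe$, and write
\[
  (1-\tau x)e(1+\tau x)=e+\tau b_1+\tau^2b_2.
\]
Both $b_1$ and $b_2$ lie in $M_{\ell-1}$ by Lemma~\ref{L:lin}(b), and
$b_1+b_2=e^g-e\notin\fa$. Dividing by $\tau^2$ shows that $b_2\in\ff$. If
$b_2\in\fa$, then $e+\tau b_1\in\fe(\tau)$, and dividing by $\tau$ shows that
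$b_1\in\ff\setminus\fa$. So in either case $\ff\cap M_{\ell-1}$ properly
contains~$\fa$. Hence $\mu(\ff)>\mu(\fe)$, which is the required contradiction.
\end{proof}

\section{Annihilators and descent}\label{S:descent}

Throughout this section we assume, for a contradiction, that
\begin{equation}\label{E:hyp}
  \textup{$G$ has an offender, but has no nontrivial cubic normal subgroup.}
\end{equation}
We work over $K=F(\xi_1,\dots,\xi_n)$ with the generic vector $\psi$.

Let $E_i=1+\fe_i$, for $1\leq i\leq r$, be the distinct conjugates of an
offender given by Theorem~\ref{T:quad}. They generate a normal subgroup $N$ of
$G$, and each $E_i$ is normal in $N$. By Lemma~\ref{L:lin}(b),
\begin{equation}\label{E:ideal}
  [e,f]\in\fe_i\qquad\textup{for all $e\in\fe_i$ and $f\in\fe_j$.}
\end{equation}

Let $A$ be maximal among the abelian normal subgroups of $G$ contained in~$N$.
Then $C_N(A)=A$. Indeed, otherwise $C_N(A)/A$ would contain a nontrivial central
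element $hA$ of $G/A$, and $\langle A,h\rangle$ would contradict maximality. In
particular $Z(N)\leq A$. Choose normal subgroups
\[
  Z(N)=A_0<A_1<\cdots<A_m=A
\]
of $G$ with $|A_{k+1}:A_k|=p$, so that $[A_{k+1},G]\leq A_k$. Let $R$ be the
commutative subalgebra of $M$ spanned by $A$. For $0\leq k\leq m$ and
$1\leq i\leq r$ define
\begin{align*}
  R_k&:=\textup{the subalgebra of $R$ spanned by $A_k$},\\
  I_k&:=\textup{the ideal of $R$ generated by $\{a-1\mid a\in A_k\}$},\\
  \fe_{i,k}&:=\{e\in\fe_i\mid ea=ae\textup{ for all $a\in A_k$}\},\\
  \fc_i&:=\fe_i\cap R.
\end{align*}
Note that $\fe_{i,0}=\fe_i$, and that $\fe_{i,m}\subseteq R$ because $C_N(A)=A$.

Call a family $Y_1,\dots,Y_r$ of $K$-subspaces of $KM$ \emph{invariant} if
$g*Y_i=Y_j$ whenever $g\in G$ and $g\fe_ig^{-1}=\fe_j$. The subspaces $R$, $R_k$
and $I_k$ are normalized by~$G$. By~\eqref{E:star}, a family is therefore
invariant if each $Y_i$ is defined by the same rule from $\psi$, these
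subspaces, and $\fe_i$.

Hypothesis~\eqref{E:hyp} is applied through the following lemma.

\begin{lemma}\label{L:zero}
\
\begin{itemize}
\item[(a)] Suppose that $Y_1,\dots,Y_r$ is an invariant family with
  $Y_i\subseteq K\fc_i$ and $\psi Y_iY_j=0$ for all $i$ and $j$. Then each $Y_i$
  is zero.
\item[(b)] Suppose that, for some $i$ and $k$, a $K$-subspace $L$ of
  $\psi K\fc_i\cap\psi KI_k$ satisfies $La=L$ for all $a\in A_k$. Then $L=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The subspace $Y:=\sum_iY_i$ of $KR$ satisfies $\psi Y^2=0$. Hence $Y^3=0$
by Lemma~\ref{L:gen}(c), and $\ol Y^{\,3}=0$ by Lemma~\ref{L:lim}. Since
$\ol{Y_i}\subseteq\fe_i$, each set $1+\ol{Y_i}$ is a subgroup of $G$. These
subgroups are permuted under conjugation by Lemma~\ref{L:gen}(a), so they
generate a normal subgroup $Q$ of $G$. Now $Q-1$ is contained in the algebra
$\ol Y+\ol Y^{\,2}$, whose cube is zero. Thus $Q$ is cubic, and $Q=1$
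by~\eqref{E:hyp}. Therefore $\dim_KY_i=\dim_F\ol{Y_i}=0$.

(b) For $1\leq j\leq r$ set
\[
  Y_j:=\{c\in K\fc_j\mid \psi c\in\psi KI_k\textup{ and }\psi cI_k=0\}.
\]
This is an invariant family. If $c\in Y_j$ and $c'\in Y_{j'}$, then
$\psi c=\psi b$ for some $b\in KI_k$, and so $\psi cc'=\psi bc'=\psi c'b=0$. By
part~(a) each $Y_j$ is zero. If $L\neq0$, then the $p$-group $A_k$ fixes a
nonzero vector of $L$. Write this vector as $\psi c$ with $c\in K\fc_i$. Then
$\psi cI_k=0$, so $c$ is a nonzero element of $Y_i$. This is a contradiction.
\end{proof}

We wish to show that no nonzero element of $K\fe_i$ annihilates $\psi$. For the
induction to work, we must also allow an element of $KR_k$ to be added.
Accordingly, define
\[
  X_{i,k}:=\{x\in K(\fe_{i,k}+R_k)\mid\psi x=0\}.
\]
For each $k$, the family $X_{1,k},\dots,X_{r,k}$ is invariant.

\begin{proposition}\label{P:descent}
We have $X_{i,k}\subseteq KR$ for $1\leq i\leq r$ and $0\leq k\leq m$.
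\end{proposition}

\begin{proof}
We use downward induction on $k$. The case $k=m$ holds as
$\fe_{i,m}\subseteq R$. Suppose that $k<m$, and that $X_{i,k+1}\subseteq KR$ for
all $i$. Write $A_{k+1}=\langle A_k,t\rangle$, and set
\[
  \fa_i:=\fe_{i,k}+R_k,\qquad\textup{and}\qquad
  \delta(x):=t^{-1}xt-x\quad\textup{for $x\in KM$.}
\]
Every element of $K\fa_i$ commutes with $KR_k$. Our aim is to prove that
$\delta$ vanishes on $X_{i,k}$. We first show that
\begin{itemize}
\item[(i)] $\delta(x)\in K(\fc_i\cap R_k\cap I_k)$ for $x\in K\fa_i$, and
\item[(ii)] $[x,y]\in K\fe_{i,k+1}$ for $x\in K\fa_i$ and $y\in K\fa_j$.
\end{itemize}
The algebra $R_k$ commutes with $t$, $\fa_i$ and $\fa_j$. By linearity we may
therefore assume that $x\in\fe_{i,k}$ and $y\in\fe_{j,k}$. As $t\in N$
normalizes $\fe_i$, we have $\delta(x)\in\fe_i$. Using $\fe_i^2=0$ gives
\[
  1+\delta(x)=(1+x)^{-1}t^{-1}(1+x)t\in[G,A_{k+1}]\leq A_k,
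\]
and (i) follows. Next, $[x,y]$ lies in $\fe_i$ by~\eqref{E:ideal}, and it
commutes with $A_k$. Since $\delta(x),\delta(y)\in R_k$, we also have
\[
  t^{-1}[x,y]t=[x+\delta(x),\,y+\delta(y)]=[x,y].
\]
Thus $[x,y]$ commutes with $A_{k+1}$, which proves (ii).

Now let $x\in X_{i,k}$ and $y\in X_{j,k}$, where possibly $i=j$. Let
$b\in KR_k$, and set $u:=\psi bt^{-1}$. We compute $uxy$ in two ways. The
matrices $x$ and $y$ annihilate $\psi$, and they commute with $b$, $\delta(x)$
and $\delta(y)$ by~(i). Hence
\begin{equation}\label{E:one}
  uxy=\psi b\,(x+\delta(x))(y+\delta(y))\,t^{-1}=\psi c,
  \quad\textup{where $c:=\delta(x)\delta(y)t^{-1}b$.}
\end{equation}
Observe that $c\in KR_{k+1}\cap KI_k$. On the other hand, Lemma~\ref{L:gen}(b)
provides $x'\in K\fa_i$ with $ux=\psi x'$. Since $\psi y=0$, we obtain
\begin{equation}\label{E:two}
  uxy=\psi x'y=\psi w,\quad\textup{where $w:=[x',y]$.}
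\end{equation}
By (ii), $w\in K\fe_{i,k+1}$. Comparing \eqref{E:one} and \eqref{E:two} shows
that $w-c\in X_{i,k+1}$. The inductive hypothesis gives $w-c\in KR$, and so
$w\in K\fe_i\cap KR=K\fc_i$. Consequently $\psi c=\psi w$ lies in
$\psi K\fc_i\cap\psi KI_k$.

As $b$ ranges over $KR_k$, the vectors $\psi c$ form the subspace
$L:=\psi\,\delta(x)\delta(y)t^{-1}KR_k$, which is stable under $A_k$. Hence
$L=0$ by Lemma~\ref{L:zero}(b), and
\begin{equation}\label{E:dd}
  \psi\,\delta(x)\delta(y)=0\qquad
  \textup{for all $x\in X_{i,k}$ and $y\in X_{j,k}$.}
\end{equation}

Set $Y_i:=\delta(X_{i,k})$. Then $Y_i\subseteq K\fc_i$ by (i). We check that
this family is invariant. Let $g\in G$ and $x\in X_{i,k}$, and write
$gtg^{-1}=at$ with $a\in A_k$. The matrix $g*x$ lies in some $X_{j,k}$, and so
commutes with $a$. Therefore
\[
  g*\delta(x)=(at)^{-1}(g*x)(at)-g*x=\delta(g*x),
\]
as required. By~\eqref{E:dd} and Lemma~\ref{L:zero}(a), each $Y_i$ is zero.

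Finally, write $x\in X_{i,k}$ as $e+b$ with $e\in K\fe_{i,k}$ and $b\in KR_k$.
Then $\delta(e)=\delta(x)=0$, so $e\in K\fe_{i,k+1}$. Thus
$x\in X_{i,k+1}\subseteq KR$, and the induction is complete.
\end{proof}

So far this section has not used the size of the offender. It enters now.

\begin{proof}[Proof of Theorem~\textup{\ref{T:cubic}}]
Assume~\eqref{E:hyp}, and keep the above notation. The subspaces
$Y_i:=\{e\in K\fe_i\mid\psi e=0\}$ form an invariant family. As
$Y_i\subseteq X_{i,0}$, Proposition~\ref{P:descent} gives $Y_i\subseteq K\fc_i$.
Hence $Y_i=0$ by Lemma~\ref{L:zero}(a). The map $e\mapsto\psi e$ from $K\fe_1$
to $K(U\fe_1)$ is therefore injective. However, $\dim\fe_1\geq\dim U\fe_1$ by
Lemma~\ref{L:lin}(a), and so
\begin{equation}\label{E:onto}
  \psi K\fe_1=K(U\fe_1).
\end{equation}

The nontrivial normal subgroup $E_1$ of $N$ meets $Z(N)=A_0$ nontrivially.
Choose $c\neq0$ with $1+c\in E_1\cap A_0$, and set $L:=\psi c\,KR_0$. Then
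$L\subseteq\psi KI_0$, and $L$ is stable under~$A_0$. Also $L\neq0$, because the
entries of $\psi$ are linearly independent over~$F$.

Let $b\in KR_0$. Since $\psi cb=(\psi b)c$ lies in $K(U\fe_1)$,
Eq.~\eqref{E:onto} shows that $\psi cb=\psi e$ for some $e\in K\fe_1$. Then
$e-cb\in X_{1,0}$, and so $e\in K\fc_1$ by Proposition~\ref{P:descent}. Thus
$L\subseteq\psi K\fc_1\cap\psi KI_0$, contrary to Lemma~\ref{L:zero}(b).

Hence \eqref{E:hyp} is impossible, and $G$ has a nontrivial cubic normal
subgroup. This subgroup contains a central element $z$ of $G$ of order $p$, and
$(z-1)^3=0$.
\end{proof}

\section{Which subgroups contain \texorpdfstring{$J(S)$}{J(S)}?}\label{S:Oliver}

First note that $\X(S;k)$ is well defined. Suppose that
$Q_0\leq\cdots\leq Q_\ell$ and $Q'_0\leq\cdots\leq Q'_{\ell'}$ are $k$-series.
The normal subgroup $\Omega_1(C_S(Q_\ell Q'_{j-1}))$ of $S$ is centralized by
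$Q_\ell$, and lies in $\Omega_1(C_S(Q'_{j-1}))$. Hence appending
$Q_\ell Q'_1,\dots,Q_\ell Q'_{\ell'}$ to the first series gives another
$k$-series.

The passage from Theorem~\ref{T:cubic} to Theorem~\ref{T:Oliver} follows the
arguments of~\cite{O} and~\cite{GHL}, with $3$ in place of $p-1$.

\begin{proof}[Proof of Theorem~\textup{\ref{T:Oliver}}]
As $p-1\geq3$, every $3$-series is a $(p-1)$-series. Thus $P:=\X(S;3)$ lies in
$\X(S)$. Set $C:=C_S(P)$. The maximality of $P$ says that
\begin{equation}\label{E:max}
  \textup{if $P\leq Q\trianglelefteq S$ and $[\Omega_1(C),Q;3]=1$, then $Q=P$.}
\end{equation}

Suppose that $C\not\leq P$. Choose $Q$ with $P<Q\leq PC$ such that $Q/P$ is
central in $S/P$. Then $[C,Q]\leq C\cap P=Z(P)$, and $Z(P)$ is centralized by
$PC$. Hence $[C,Q;2]=1$, contrary to~\eqref{E:max}. Therefore $C=Z(P)$, and
$V:=\Omega_1(C)$ is an $F$-vector space on which $S$ acts by conjugation.
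Applying~\eqref{E:max} to $Q=C_S(V)$ shows that $G:=S/P$ acts faithfully on~$V$.
By~\eqref{E:max} again, $G$ has no nontrivial cubic normal subgroup. Thus $G$
has no offender, by Theorem~\ref{T:cubic}.

Let $B$ be an elementary abelian subgroup of $S$ of greatest order, and set
$E:=BP/P$. The group $(B\cap P)V$ is elementary abelian, so its order is at
most~$|B|$. Since $B\cap V\leq C_V(E)$, we have
\[
  |E|=|B:B\cap P|\geq|(B\cap P)V:B\cap P|=|V:B\cap V|\geq|V:C_V(E)|.
\]
As $E$ is not an offender, it must be trivial. Hence $B\leq P$, and
$J(S)\leq P$.
\end{proof}

For $p=3$ one would need a \emph{quadratic} normal subgroup in
Theorem~\ref{T:cubic}. The cube in our bound comes only from
Lemma~\ref{L:gen}(c), and that lemma cannot be sharpened. To see this, let $U_0$
have basis $u_0,u_1,u_2$, and let $\fa$ be the $2$-dimensional space of linear
maps $U_0\to Fu_0$ which annihilate $u_0$. Take $U=U_0\otimes U_0$, and let $R$
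be the commutative algebra generated by $\fa\otimes1$ and $1\otimes\fa$. The
vectors $\psi(a\otimes b)$ with $a,b\in K\fa$ all lie on the line spanned by
$u_0\otimes u_0$. Hence $\psi(a\otimes b)=0$ for some nonzero $a$ and $b$. The
span $Y$ of $a\otimes1$ and $1\otimes b$ then satisfies $\psi Y^2=0$ and
$Y^2\neq0$.

A further idea is therefore needed for the following problem, which is the
quadratic conjecture of~\cite{GHM2}.

\begin{problem}
If $G$ has an offender, must some nontrivial central element of $G$ be
quadratic? \textup{(}For $p=3$ this is equivalent to the remaining case of
Oliver's conjecture.\textup{)}
\end{problem}

\begin{thebibliography}{99}

\bibitem{AG} J.\,L. Alperin and G. Glauberman, Limits of abelian subgroups of
finite $p$-groups, \emph{J. Algebra} \textbf{203} (1998), 533--566.

\bibitem{C} A. Chermak, Fusion systems and localities, \emph{Acta Math.}
\textbf{211} (2013), 47--139.

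\bibitem{Fl} H. Flanders, On spaces of linear transformations with bounded
rank, \emph{J. London Math. Soc.} \textbf{37} (1962), 10--16.

\bibitem{GPX} S.\,P. Glasby, C.\,E. Praeger and B. Xia, Decomposing modular
tensor products, and periodicity of `Jordan partitions', \emph{J. Algebra}
\textbf{450} (2016), 570--587.

\bibitem{GlL} G. Glauberman and J. Lynd, Control of fixed points and existence
and uniqueness of centric linking systems, \emph{Invent. Math.} \textbf{206}
(2016), 441--484.

\bibitem{GHL} D.\,J. Green, L. H\'ethelyi and M. Lilienthal, On Oliver's
$p$-group conjecture, \emph{Algebra Number Theory} \textbf{2} (2008), 969--977.

\bibitem{GHM1} D.\,J. Green, L. H\'ethelyi and N. Mazza, On Oliver's $p$-group
conjecture:~II, \emph{Math. Ann.} \textbf{347} (2010), 111--122.

\bibitem{GHM2} D.\,J. Green, L. H\'ethelyi and N. Mazza, On a strong form of
Oliver's $p$-group conjecture, \emph{J. Algebra} \textbf{342} (2011), 1--15.

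\bibitem{GrL} D.\,J. Green and J. Lynd, Weak closure and Oliver's $p$-group
conjecture, \emph{Israel J. Math.} \textbf{197} (2013), 497--507.

\bibitem{KS} J. Koll\'ar and E. Szab\'o, Fixed points of group actions and
rational maps, appendix to Z.~Reichstein and B.~Youssin, Essential dimensions
of algebraic groups and a resolution theorem for $G$-varieties,
\emph{Canad. J. Math.} \textbf{52} (2000), 1018--1056.

\bibitem{L} J. Lynd, 2-subnormal quadratic offenders and Oliver's $p$-group
conjecture, \emph{Proc. Edinb. Math. Soc.} \textbf{56} (2013), 211--222.

\bibitem{O} B. Oliver, Equivalences of classifying spaces completed at odd
primes, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{137} (2004),
321--347.

\bibitem{T} F.\,G. Timmesfeld, A remark on Thompson's replacement theorem and a
consequence, \emph{Arch. Math. (Basel)} \textbf{38} (1982), 491--495.

\end{thebibliography}

\end{document}
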